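\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\scalar}[2]{\langle #1,#2\rangle}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\emp}{emp}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title{Deterministic chaos in large random neural networks}
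\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the recurrent network $x_{t+1}=\tanh(Xx_t)$, where $X$ is an $n\times n$ matrix with independent centered Gaussian entries of variance $g^2/n$. The matrix is sampled once, and there is no noise. Mean-field theory predicts chaos as soon as the limiting spectral radius $g$ exceeds one. The usual rigorous derivations rely on the part of $X$ that the orbit has not yet seen, and nothing of it is left after $n$ steps. We prove that, for every $g>1$, typical orbits obey the prediction up to time $\exp(n^c)$. The activity has the mean-field distribution at every time, distant times are uncorrelated, and the $n^{1-\eps}$ largest finite-time Lyapunov exponents all take the positive mean-field value. We also show that the topological entropy of the network is $n^{1-o(1)}$.
\end{abstract}

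\section{Introduction}

The eigenvalues of a large random matrix $X$ with independent centered entries fill a disk. If the variances $S=(s_{ij})$ are of order $1/n$, then the inhomogeneous circular law of Alt, Erd\H os and Kr\"uger \cite{AEK18,AEK21} shows that the spectral radius of $X$ is asymptotically $\sqrt{\rho(S)}$, where $\rho(S)$ is the spectral radius of $S$. A principal motivation in \cite{AEK18} is the \emph{transition to chaos} predicted by Sompolinsky, Crisanti and Sommers \cite{SCS}: a neural network with coupling matrix $X$ should become chaotic when this radius crosses one. The spectrum of $X$, however, only shows that the state of rest becomes unstable. It does not say what the nonlinear dynamics does after leaving that state.

In discrete time, the standard model is the iteration of the map
\begin{equation}\label{eq:f}
 f\colon[-1,1]^n\to[-1,1]^n,\qquad f(x):=\tanh(Xx),
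\end{equation}
with $s_{ij}=g^2/n$. Mean-field theory treats the inputs $(Xx_t)_i$ of the neurons as independent Gaussian variables. For $g>1$ it predicts a stationary state with an explicit positive Lyapunov exponent $\lambda$, found by Molgedey, Schuchhardt and Schuster \cite{MSS}. Simulations \cite{EWA} indicate that the chaos is \emph{extensive}, i.e., that the entropy and the number of unstable directions are proportional to $n$. Large-$n$ formulas for the whole Lyapunov spectrum of such networks were recently derived in \cite{Clark1,WangDai}.

On bounded time intervals, mean-field theory was justified by Ben Arous and Guionnet \cite{BG} for spin glass dynamics, and in \cite{MS,CT} for neural networks. These results take $n\to\infty$ first. Chaos is a property of one network observed for a long time, and the two limits need not commute \cite[Section~4]{SC}. Growing times have been reached for the related approximate message passing algorithms, namely $\log n/\log\log n$ steps in \cite{RV} and $n/\mathrm{polylog}\,n$ steps in certain spiked models \cite{LW}. The underlying conditioning method \cite{Bol,BM} reveals the action of $X$ on one new vector in each step, so it ends at $t=n$. From then on the orbit determines $X$, and one faces a smooth deterministic system with no apparent invariant cones. Lower bounds on Lyapunov exponents are notoriously difficult in that situation unless noise is added, as in \cite{BXY}.

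In this paper we go beyond the time scale $n$ without adding noise. For every $g>1$ and $\eps>0$, we show that a typical orbit of \eqref{eq:f} follows mean-field theory at all times $t\le\exp(n^c)$. In particular, the singular values of the Jacobian satisfy
\[
 \frac1t\log\sigma_j\big(Df^t(x_0)\big)=\lambda+o(1),\qquad j\le n^{1-\eps},\quad \log n\ll t\le \exp(n^c).
\]
Our construction continues for all times on a set of initial data whose volume decays at a rate of at most $\exp(-n^c)$. It follows that the topological entropy of $f$, which is defined by the limit $t\to\infty$ at fixed $n$, is at least of order $n^{1-\eps}$. To our knowledge, mean-field behavior of typical noise-free orbits had not been established at any time beyond $n$.

The idea is to let the chaos supply the randomness that $X$ no longer provides. We follow a short curve of initial data. At any later time, its image consists of short pieces that are nearly polynomial. There are few enough polynomial curves to prove mean-field estimates for all of them simultaneously, and the age of a piece then plays no role. The price is an exceptional subspace, depending on the piece, on which $X$ may be atypical. The main work is to show that the dynamics keeps almost all points of the piece away from this subspace.

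Several ingredients have predecessors. The subdivision of curves is modeled on standard pairs \cite{CD} and on Yomdin's reparametrizations \cite{Yom}. The exceptional subspace is an analogue of presampling for random oracles \cite{Unruh}. Splitting the nonlinearity into its first Hermite component and a remainder underlies the linear equivalence studied in \cite{Clark2}.

We do not prove that typical orbits stay chaotic forever. This would require excluding attracting orbits of extremely long period, or bounding their basins, cf.\ \cite{Newhouse}. Our entropy bound misses extensivity by a factor $n^{o(1)}$. Continuous time and non-constant variance profiles are not treated.

\paragraph{Notation}
For $x,y\in\R^n$ we set $\scalar xy:=n^{-1}\sum_ix_iy_i$, $\norm x^2:=\scalar xx$ and $\emp(x):=n^{-1}\sum_i\delta_{x_i}$. Functions, products, absolute values and inequalities act componentwise on $\R^n$. The auxiliary spaces $\R^k$ and $\R^L$ carry the usual Euclidean norm $\abs\cdot$. Operator norms are the induced ones, and $\norm\cdot_\HS$ is the unnormalized Hilbert--Schmidt norm. We write $\phi:=\tanh$, $x_t:=f^t(x)$, and $\sigma_1\ge\dots\ge\sigma_n$ for singular values. The map $f$ is defined on all of $\R^n$ by \eqref{eq:f}. The $1$-Wasserstein distance is $W_1$, and $Z$ is a standard Gaussian variable. Times are nonnegative integers.

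\section{Main results}

\noindent\textbf{Assumptions}:
\begin{enumerate}[(A)]
\item The entries of $X\in\R^{n\times n}$ are independent with law $N(0,g^2/n)$, where $g>1$ is fixed.
\item The initial state $x_0$ is uniformly distributed on $[-1,1]^n$ and independent of $X$.
\end{enumerate}
The mean-field equation for $\norm{x_t}^2$ is given by the function $F(u):=\E\,\phi(g\sqrt u\,Z)^2$.

\begin{lem}[Mean-field state]\label{lem:q}
The equation $F(q)=q$ has a unique solution $q>0$. It satisfies $0<F'(q)<1$ and attracts every compact subset of $(0,\infty)$ under iteration of $F$. Moreover,
\begin{equation}\label{eq:lambda}
 \lambda:=\frac12\log\Big(g^2\,\E\,\phi'(g\sqrt q\,Z)^2\Big)>0 .
\end{equation}
\end{lem}

We measure the distance of a state from the mean-field prediction by
\[
 \cW(x):=W_1\big(\emp(Xx),N(0,g^2q)\big).
\]

\begin{thm}[Chaos along typical orbits]\label{thm:main}
Assume (A) and (B) and let $\eps\in(0,1)$. There are $c,C>0$, depending only on $g$ and $\eps$, such that for large $n$, with probability at least $1-\exp(-n^c)$, the following hold simultaneously for all $1\le t\le\exp(n^c)$.
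\begin{enumerate}[(i)]
\item (Activity)
\begin{equation}\label{eq:act}
 \cW(x_t)\le Ce^{-ct}+n^{-c}.
\end{equation}
\item (Lyapunov exponents) For all $1\le j\le n^{1-\eps}$,
\begin{equation}\label{eq:lyap}
 \Big|\frac1t\log\sigma_j\big(Df^t(x_0)\big)-\lambda\Big|\le\frac{C\log n}t+n^{-c}.
\end{equation}
\item (Loss of memory) $\abs{\scalar{x_s}{x_t}}\le n^{-c}$ for all $0\le s\le t-n^\eps$.
\end{enumerate}
\end{thm}

\begin{rem}
We have $Df(x)=\diag(\phi'(Xx))X$. If the diagonal factor were independent of $X$, this matrix would have the variance profile $s_{ij}=g^2\phi'((Xx)_i)^2/n$. By \eqref{eq:act}, this profile satisfies $\sqrt{\rho(S)}=e^\lambda+o(1)$ for large $t$. Thus \eqref{eq:lyap} says that the expansion per step is the radius of the associated inhomogeneous circular law.
\end{rem}

The next theorem has no restriction on time.

\begin{thm}[Escape rate and entropy]\label{thm:entropy}
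Assume (A) and let $\eps\in(0,1)$. With constants as above and for large $n$, the matrix $X$ has the following properties with probability at least $1-\exp(-n^c)$.
\begin{enumerate}[(i)]
\item For every $t_*\in\N$, the set of $x_0\in[-1,1]^n$ for which \eqref{eq:act} and the lower bound on $\sigma_j$ in \eqref{eq:lyap} hold for all $t\le t_*$ has normalized volume at least $\frac12\exp(-t_*e^{-n^c})$. There are initial states for which they hold at all times.
\item The topological entropy satisfies $\frac\lambda2\,n^{1-\eps}\le\htop(f)\le n\log(3g)$.
\end{enumerate}
\end{thm}

\begin{coro}[Many positive exponents]\label{coro}
With the same probability, $f$ has an ergodic invariant measure with entropy at least $cn^{1-\eps}$ and with at least $cn^{1-\eps}$ positive Lyapunov exponents.
\end{coro}

\subsection{Short outline of the proof}

Time is divided into blocks of length $T$, a small power of $n$. Call a pair of orbits \emph{regular} if their norms and their distance follow the mean-field recursion up to a small error $\delta$. Call a curve of length about $e^{-CT}$ \emph{good} if all pairs of its points are regular during the next $K$ blocks. We show that the image of a good curve under $f^T$ consists of good curves, apart from a fraction $e^{-cT}$. To do so, we have to extend regularity by one block.

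Up to a negligible error, the curve belongs to a deterministic finite family. Atypical behavior of a single orbit is not unlikely enough for a union bound over this family, but atypical behavior of many orbits in succession is. In Section~\ref{sec:prop} we therefore reveal atypical orbits one by one until none is left. They span a subspace $E$ of dimension $o(n)$, and given the action of $X$ on $E$, \emph{every} orbit of the curve is typical. An orbit that is almost orthogonal to $E$ at one time stays so, and hence stays regular. The reason is that its component in $E$ feels only the averaged Jacobian $(\E\phi')X$. This matrix is stable although the true Jacobians expand, because $(\E\phi')^2<\E(\phi')^2$.

It remains to see that few orbits are close to $E$. Regularity makes distinct orbits orthogonal up to $O(\delta)$. This alone is insufficient, since $\dim E$ is much larger than $1/\delta$. In Section~\ref{sec:deloc} we use that the nonlinear part of $\phi$ cubes small overlaps. Repeated use of this gain shows that many almost orthogonal orbits cannot all be close to a subspace of dimension $\dim E$. Section~\ref{sec:proofs} carries out the induction. A frame of $n^{1-\eps}$ tangent vectors is transported along with the curve, and this yields the Lyapunov exponents and the entropy.

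\section{Mean-field equations and their stability}

\begin{conv}
Constants $c,C>0$ depend only on $g$ and $\eps$, and $n$ is large. We write $a\lesssim b$ or $a=O(b)$ if $\abs a\le Cb$, and $a\sim b$ if $a\lesssim b\lesssim a$. We set $\Lambda:=\log(3g)>\lambda$ and
\[
 k:=\lfloor n^{1-\eps}\rfloor,\quad T:=\lfloor n^{\eps/1000}\rfloor,\quad B:=\lceil n^{\eps/200}\rceil,\quad\delta:=B^{-2},\quad r_*:=k\delta^{-5}.
\]
We will use that $\log^2n=o(T)$, $T^4=o(B)$ and $r_*=o(n\delta^{90})$.
\end{conv}

\subsection{Analysis of the mean-field equations}

Let $Y,Y'$ be jointly Gaussian and centered, with variance $g^2q$ and correlation $r$. Define
\[
 \Phi(r):=q^{-1}\E\,\phi(Y)\phi(Y'),\qquad d:=\E\,\phi'(Y).
\]

\begin{proof}[Proof of Lemma \ref{lem:q}]
The function $F$ is smooth on $[0,\infty)$. Since $0<y\phi'(y)<\phi(y)$ for $y>0$, we have $0<uF'(u)<F(u)$ for $u>0$. Hence $F$ increases, and $F(u)/u$ decreases strictly from $g^2$ to $0$. This proves the claims about $q$.

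As $\phi$ is odd and not linear, its Hermite expansion gives $\Phi(r)=\sum_{j\text{ odd}}w_jr^j$ with $w_j\ge0$, $\sum w_j=1$ and $w_1<1$. Gaussian integration by parts gives $\Phi'(r)=g^2\E\phi'(Y)\phi'(Y')>0$ and shows that $\Phi$ is smooth on $[-1,1]$. Therefore
\begin{equation}\label{eq:twoslopes}
 (gd)^2=\Phi'(0)=w_1<1<\sum_jjw_j=\Phi'(1)=e^{2\lambda}.\qedhere
\end{equation}
\end{proof}

The mean-field equation for the distance $h$ of two orbits is given by
\[
 H(h):=\Big[2q\Big(1-\Phi\big(1-\tfrac{h^2}{2q}\big)\Big)\Big]^{1/2},\qquad0\le h\le2\sqrt q .
\]
We set $H(h):=h$ for larger $h$. The distance of two orthogonal vectors of norm $\sqrt q$ is $h_*:=\sqrt{2q}$.

\begin{lem}[Separation]\label{lem:H}
The function $H(h)/h$ is Lipschitz on $[0,\infty)$, with value $e^\lambda$ at $0$. Suppose that $0<h_0\le h_*$ and $\abs{h_{s+1}-H(h_s)}\le2\delta h_s$ for $s<t$. Then $h_{s+1}\ge(1-C\delta)h_s$ for $s<t$. If $t\ge C\log(n/h_0)$, then $\abs{h_t-h_*}\lesssim\delta$.
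\end{lem}

\begin{proof}
The first claim follows from $(H(h)/h)^2=\int_0^1\Phi'(1-uh^2/(2q))\,\di u$. The function $H$ increases, $H(h_*)=h_*$ and $H'(h_*)=w_1<1$. Thus $H$ is a strict contraction on a fixed neighborhood of $h_*$. Below this neighborhood we have $H(h)\ge(1+c)h$, because $\Phi(r)<r$ on $(0,1)$ and $\lambda>0$. So $h_s$ never exceeds $h_*+C\delta$. It grows geometrically until it reaches the neighborhood, and then it approaches $h_*$ geometrically up to an error $O(\delta)$.
\end{proof}

By Lemma~\ref{lem:H} we can fix an integer $K\ge3$, independent of $n$, such that for these sequences
\begin{equation}\label{eq:K}
 h_0\ge e^{-4\Lambda T},\quad t\ge(K-2)T\qquad\Longrightarrow\qquad\abs{h_t-h_*}\lesssim\delta .
\end{equation}

\subsection{Queries and linear stability}

We reveal $X$ one direction at a time. Suppose that orthonormal vectors $e_1,\dots,e_j$ and the \emph{answers} $Xe_1,\dots,Xe_j$ are known, and let $x$ be a measurable function of these data. To \emph{query} $x$ means to reveal $Xe_{j+1}$, where $e_{j+1}$ is the normalized component of $x$ orthogonal to $e_1,\dots,e_j$. If this component vanishes, we choose another orthogonal unit vector by a fixed rule. After the query, $Xx$ is known. We always make fewer than $n$ queries.

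Given the first $j$ answers, the restriction of $X$ to $\{e_1,\dots,e_j\}^\perp$ still has its original law. This follows by induction from rotation invariance, and it is the conditioning lemma of \cite{Bol,BM}. We use it in the following form.

\begin{lem}[Queries]\label{lem:query}
Let $\Pi$ be the orthogonal projection onto $\mathrm{span}(e_1,\dots,e_j)$, and let the next $L$ answers be the columns of $G\in\R^{n\times L}$. Given the first $j$ answers, the entries of $G$ are independent with law $N(0,g^2)$. Each $x$ among the $L$ newly queried vectors satisfies
\[
 Xx=X\Pi x+Ga(x),
\]
where $a(x):=(\scalar{e_{j+i}}x)_{i=1}^L$ is the coordinate vector of $x-\Pi x$.
\end{lem}

The vector $a(x)$ depends on $G$, so our estimates on $G$ will be uniform in it.

Let $\mathcal D_\eta$ be the set of diagonal matrices with diagonal entries in $[0,1]$, at most $\eta n$ of which differ from $d$.

\begin{lem}[Linear stability]\label{lem:stab}
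There are constants $\ell\in\N$, $\eta>0$ and an event $\Omega$ of probability at least $1-e^{-cn}$ on which $X$ is invertible, $\norm X\le3g$, and
\[
 \norm{D_\ell X\cdots D_1X}\le\tfrac18\qquad\text{for all }D_1,\dots,D_\ell\in\mathcal D_\eta .
\]
In particular, $\norm{(dX)^j}\lesssim e^{-cj}$ on $\Omega$ for all $j$.
\end{lem}

\begin{proof}
Bai and Yin \cite{BY} proved that $\limsup_n\norm{X^j}\le(j+1)g^j$ almost surely, for each fixed $j$. The function $\norm{X^j}$ is Lipschitz on the set $\norm X\le3g$. By Gaussian concentration, $\norm{X^j}\le(j+2)g^j$ thus holds for all $j\le\ell$ with probability at least $1-e^{-cn}$.

Write $D_j=d+\Delta_j$ and expand the product. The terms with at most one factor $\Delta_j$ have total norm at most $C\ell^3(gd)^\ell$. By \eqref{eq:twoslopes} we can fix $\ell$ so that this is below $1/16$. Every other term contains a factor $\Delta_{i+j}X^j\Delta_i$ with $1\le j<\ell$. It remains to show that these factors are arbitrarily small when $\eta$ is small.

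Fix unit vectors $u,u'$ and query $u,Xu,\dots,X^{\ell-1}u$. Then $X^ju=Ga$ with $\abs a\le\norm X^{j-1}$, so $\abs{\scalar{u'}{X^ju}}\le\norm X^{j-1}\abs{G^tu'}/n$. For fixed $\zeta>0$, the probability that $\abs{G^tu'}>\zeta n$ is at most $e^{-c\zeta^2n}$. Let $u,u'$ run through $1/4$-nets of the unit spheres of all coordinate subspaces of dimension $\lfloor\eta n\rfloor$. There are at most $\exp(Cn\eta\log(1/\eta))$ such pairs. A union bound completes the proof if we choose first $\zeta$ and then $\eta$ small.
\end{proof}

\section{Propagation of regularity}\label{sec:prop}

\begin{defi}[Regular pairs]\label{def:reg}
Let $x\ne x'$ and $h_t:=\norm{x_t-x_t'}$. The pair $(x,x')$ is \emph{$\tau$-regular at time $t$} if
\[
 \big|\norm{x_t}^2-q\big|\le\tau,\qquad\big|\norm{x_t'}^2-q\big|\le\tau,\qquad\cW(x_t)\le\tau,\qquad\Big|\frac{h_{t+1}}{h_t}-\frac{H(h_t)}{h_t}\Big|\le\tau .
\]
A tangent vector $u\neq0$ at $x$ is $\tau$-regular at time $t$ if the same holds with $x'=x$ and $h_t:=\norm{Df^t(x)u}$, and with $e^\lambda$ in place of $H(h_t)/h_t$.
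\end{defi}

A \emph{cloud} is a set of at most $e^{kT^2}$ pairs $(x,x')$ with $\norm x,\norm{x'}\le2$ and $0<\norm{x-x'}\le h_*$. We set $t_0:=(K-1)T$.

\begin{pro}[Exceptional subspace]\label{pro:A}
Fix a deterministic family of at most $e^{nkT^2}$ clouds. On $\Omega$, outside an event of probability $e^{-n}$, every cloud $\mathcal C$ in the family admits an orthogonal projection $\Pi$ of rank at most $r_*$ with the following property. If $(x,x')\in\mathcal C$ is $2\delta$-regular at all times $t\le KT$ and
\begin{equation}\label{eq:away}
 \norm{\Pi x_{t_0}}\le2\delta^{1/8},\qquad\norm{\Pi x'_{t_0}}\le2\delta^{1/8},
\end{equation}
then it is $\delta/2$-regular at all times $KT\le t\le(K+1)T$.
\end{pro}

The proof uses the following estimates, which are proved in the appendix. For $a,a'\in\R^L$ and a vector $\Gamma\sim N(0,g^2I_L)$, let
\[
 \Delta(a,a'):=\big(\E\,[\phi(a\cdot\Gamma)-\phi(a'\cdot\Gamma)]^2\big)^{1/2}.
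\]
For $\mu\in\R^n$, let $\hat\mu$ be obtained by clipping its entries to $[-\eta^{-1/2}\norm\mu,\eta^{-1/2}\norm\mu]$. It differs from $\mu$ in at most $\eta n$ coordinates.

\begin{lem}[Uniform Gaussian estimates]\label{lem:G}
Fix $\eta>0$ and subspaces $E,E'\subset\R^n$ of dimension at most $r_*$. Let $\Pi$ be the orthogonal projection onto $E$. Let $G\in\R^{n\times L}$, $L\lesssim T$, have independent $N(0,g^2)$ entries. With probability at least $1-e^{-cn\delta^4}$, the following hold for all $\abs a,\abs{a'}\le2$ and all $\mu\in E'$, where $y:=Ga$, $y':=Ga'$ and $b:=\abs{a-a'}$:
\begin{align}
 &\big|\norm{\phi(y)-\phi(y')}^2-\Delta(a,a')^2\big|\le\delta^2b^2,\label{G1}\\
 &\big|\norm{\phi(y)}^2-\norm{\phi(y')}^2-F(\abs a^2)+F(\abs{a'}^2)\big|\le\delta^2b,\label{G2}\\
 &\norm{\Pi(\phi(y)-\phi(y'))}\le\delta^2b,\qquad
 \big\|\Pi\big[\big(\phi'(y)-\E\phi'(g\abs aZ)\big)\hat\mu\big]\big\|\le\delta^2\norm\mu,\label{G3}\\
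 &\norm{(\abs{y-y'}-b\log n)_+}\le\delta^2b,\label{G4}\\
 &W_1\big(\emp(y),N(0,g^2\abs a^2)\big)\le\delta^2.\label{G5}
\end{align}
\end{lem}

\begin{proof}[Proof of Proposition \ref{pro:A}]
The proof has three steps.

\medskip\noindent\emph{Step 1: Construction of $\Pi$.}
Fix a cloud $\mathcal C$. Suppose that at most $r_*$ queries have been made. Let $E$ be the span of the corresponding vectors $e_i$, and let $\Pi$ be the projection onto $E$. Both $E$ and $XE$ are known. We define two kinds of \emph{probes}. Each makes $O(T)$ further queries, with answer matrix $G$, and may raise an \emph{alarm}.

A probe of the first kind is labeled by a pair $(x,x')\in\mathcal C$. It queries $x_t$ and $x_t'$ successively for $t=0,\dots,(K+1)T$. It raises an alarm if the conclusion of Lemma~\ref{lem:G} fails with $E':=XE$. The conditional alarm probabilities of these probes sum to at most $e^{kT^2-cn\delta^4}$, and $kT^2=o(n\delta^4)$.

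Let $\zeta>0$ be a small constant, depending on $g$ and $\ell$. A probe of the second kind is labeled by $D_1,\dots,D_\ell$ from a $\zeta$-net of $\mathcal D_\eta$ in operator norm, and by a point of a $\zeta$-net of the unit ball of $\R^{r_*}$. The first $\dim E$ coordinates of this point specify a vector $u_0\in E$. The probe queries $u_0,\dots,u_{\ell-1}$, where $u_j:=D_jXu_{j-1}$. It raises an alarm if $\norm{\Pi D_jG}_\HS^2>\zeta^2n$ for some $j$. Since $\Pi D_j$ is a known contraction of rank $o(n)$, this has conditional probability at most $e^{-c\zeta^2n}$. There are at most $(C/\zeta)^{r_*+\ell\eta n}\binom n{\lfloor\eta n\rfloor}^\ell$ labels. We decrease $\eta$, which preserves Lemma~\ref{lem:stab}, so that these alarm probabilities sum to at most $e^{-cn}$.

The bounds on the alarm probabilities do not depend on the earlier answers. Let $j_*:=kT^3\delta^{-4}$, and note that $j_*$ probes make $o(r_*)$ queries. We sum over the clouds and over all sequences of $j_*$ labels, and we condition successively. The probability that some cloud admits $j_*$ consecutive probes that all raise an alarm, starting with no queries made, is at most
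\[
 \exp(nkT^2-cj_*n\delta^4)\le e^{-n}.
\]
We exclude this event. Start with $E=0$, and as long as there is a probe that would raise an alarm, perform one. This procedure stops after fewer than $j_*$ probes. From now on $E$ and $\Pi$ refer to its final state. Then $\dim E\le r_*$, and \emph{no} probe started from this state raises an alarm.

In a probe of the second kind, Lemma~\ref{lem:query} gives $\Pi u_j=\Pi D_jX\Pi u_{j-1}+\Pi D_jGa(u_{j-1})$. The last term has norm at most $\zeta(3g)^\ell$. We iterate this identity, use $\norm{u_\ell}\le1/8$ from Lemma~\ref{lem:stab}, and remove the nets. For small $\zeta$ we obtain
\begin{equation}\label{eq:compressed}
 \norm{(\Pi D_\ell X)\cdots(\Pi D_1X)\Pi}\le\tfrac14\qquad\text{for all }D_1,\dots,D_\ell\in\mathcal D_\eta .
\end{equation}

\medskip\noindent\emph{Step 2: One step of the dynamics.}
In this step, $x$ is any vector queried in a probe of the first kind, and $x'$ is either $0$ or another vector queried in the same probe. Set
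\begin{gather*}
 h:=\norm{x-x'},\qquad p:=\norm{\Pi(x-x')},\qquad v:=\big|\norm x^2-\norm{x'}^2\big|,\\
 \alpha:=\norm{\Pi x}+\big|\norm x^2-q\big|,\qquad\beta:=\delta^2+\norm{\Pi x'}\log n .
\end{gather*}
We claim that, for some $D\in\mathcal D_\eta$,
\begin{align}
 \norm{\Pi(f(x)-f(x'))-\Pi DX\Pi(x-x')}&\lesssim\alpha p+\beta h,\label{A1}\\
 \big|\norm{f(x)}^2-\norm{f(x')}^2-F(\norm x^2)+F(\norm{x'}^2)\big|&\lesssim p+(\norm{\Pi x}+\beta)h,\label{A2}\\
 \big|\norm{f(x)-f(x')}-H(h)\big|&\lesssim p+v+(\alpha+\beta)h,\label{A3}\\
 \cW(x)&\lesssim\alpha+\delta^2.\label{A4}
\end{align}
By Lemma~\ref{lem:query}, $Xx=z+y$ and $Xx'=z'+y'$ with $z:=X\Pi x$, $z':=X\Pi x'$, $y=Ga$ and $y'=Ga'$. Here $\abs a^2=\norm x^2-\norm{\Pi x}^2$, likewise for $a'$, and $b^2=h^2-p^2$. The bound \eqref{A4} follows at once from \eqref{G5}. With $\mu:=z-z'$ we have $\norm\mu\lesssim p$ and
\begin{equation}\label{eq:split}
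 f(x)-f(x')=\phi(y)-\phi(y')+\tilde d\mu+w,
\end{equation}
where
\[
 \tilde d:=\int_0^1\phi'(y+z'+u\mu)\,\di u,\qquad w:=\int_{y'}^y\big[\phi'(z'+u)-\phi'(u)\big]\di u .
\]
Since $\abs w\le\min(1,\abs{z'})\abs{y-y'}$, the bound \eqref{G4} gives $\norm w\lesssim\beta h$.

To prove \eqref{A1}, write $\tilde d\mu=[d\hat\mu+\tilde d(\mu-\hat\mu)]+(\tilde d-d)\hat\mu$. The bracket equals $D\mu$, where $D_{ii}$ is a convex combination of $d$ and $\tilde d_i$, equal to $d$ whenever $\hat\mu_i=\mu_i$. Hence $D\in\mathcal D_\eta$. We also have $\abs{\tilde d-\phi'(y)}\le\abs z+\abs{z'}$, $\abs{\E\phi'(g\abs aZ)-d}\lesssim\alpha$ and $\max_i\abs{\hat\mu_i}\lesssim p$. The second bound in \eqref{G3} therefore yields $\norm{\Pi[(\tilde d-d)\hat\mu]}\lesssim(\alpha+\beta)p$. Together with the first bound in \eqref{G3}, this proves \eqref{A1}.

For \eqref{A2}, take the scalar product of \eqref{eq:split} with $f(x)+f(x')$. This vector is within $O(\norm{\Pi x}+\norm{\Pi x'})$ of $\phi(y)+\phi(y')$. So \eqref{G1} and \eqref{G2} give \eqref{A2} with $\abs a^2,\abs{a'}^2$ as the arguments of $F$. Since $\norm{\Pi x}^2-\norm{\Pi x'}^2=O(p)$ and $F$ is smooth, changing the arguments to $\norm x^2,\norm{x'}^2$ costs $O(p+\norm{\Pi x}h)$.

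For \eqref{A3}, note that $\Delta(a,a')\sim b$, because $\phi'>0$ and $a,a'$ are bounded. By \eqref{eq:split} and \eqref{G1},
\begin{equation}\label{eq:Delta}
 \norm{f(x)-f(x')}=\Delta(a,a')+O(p+\beta h).
\end{equation}
If $\abs a^2=\abs{a'}^2=q$, then $\Delta(a,a')=H(b)$. In general,
\begin{equation}\label{eq:DeltaH}
 \Delta(a,a')=H(b)+O\big(\big|\abs a^2-\abs{a'}^2\big|+\big|\abs a^2-q\big|\,b\big).
\end{equation}
This is trivial if $\abs a^2\le q/2$. Otherwise, first move $a'$ radially to the sphere of radius $\abs a$ and use that $\Delta$ is Lipschitz. Then rescale both vectors to norm $\sqrt q$. As $y\phi'(y)$ is Lipschitz, rescaling by a factor $s\sim1$ changes $\Delta(a,a')$ by $O(\abs{s-1}\abs{a-a'})$. This proves \eqref{eq:DeltaH}, and \eqref{A3} follows.

\medskip\noindent\emph{Step 3: Iteration.}
Let $(x,x')$ satisfy the assumptions of the proposition, and let $KT\le t\le(K+1)T$. By induction we may assume that the pair is $2\delta$-regular at all times $s<t$. Set $\kappa:=(1+F'(q))/2<1$.

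We first apply Step 2 to $(x_s,0)$. For $t_0\le s<t$, \eqref{A1} and \eqref{A2} become
\begin{align*}
 \norm{\Pi x_{s+1}-\Pi D_sX\Pi x_s}&\lesssim(\norm{\Pi x_s}+\delta)\norm{\Pi x_s}+\delta^2,\\
 \big|\norm{x_{s+1}}^2-q\big|&\le\kappa\big|\norm{x_s}^2-q\big|+C(\norm{\Pi x_s}+\delta^2).
\end{align*}
By \eqref{eq:compressed}, the first inequality implies $\norm{\Pi x_{s+\ell}}\le\frac12\norm{\Pi x_s}+C\delta^2$ whenever $s+\ell\le t$ and $\norm{\Pi x_s}$ is below a small constant. At the intermediate times, the projection has norm $O(\norm{\Pi x_s}+\delta^2)$. We start this recursion with \eqref{eq:away}, insert the result into the second inequality, and argue in the same way for $x'$. Since $T\gg\log n$, we get
\begin{equation}\label{eq:onepoint}
 \norm{\Pi x_s}+\norm{\Pi x_s'}+\big|\norm{x_s}^2-q\big|+\big|\norm{x_s'}^2-q\big|\lesssim\delta^2,\qquad t_0+T/3\le s\le t .
\end{equation}

Now apply Step 2 to $(x_s,x_s')$ for these times, and denote the resulting quantities by $h_s,p_s,v_s$. We have $\alpha+\beta\lesssim\delta^2\log n$. Lemma~\ref{lem:H} gives $(1-C\delta)h_s\le h_{s+1}\le3gh_s$ for $s<t$. By \eqref{A1} and \eqref{eq:compressed},
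\[
 \frac{p_{s+1}}{h_{s+1}}\lesssim\frac{p_s}{h_s}+\delta^2\log n,\qquad\frac{p_{s+\ell}}{h_{s+\ell}}\le\frac12\,\frac{p_s}{h_s}+C\delta^2\log n,
\]
as long as the indices do not exceed $t$. Since $p_s\le h_s$, it follows that $p_s\lesssim h_s\delta^2\log n$ for $t_0+2T/3\le s\le t$. In this range, \eqref{A2} yields
\begin{equation}\label{eq:v}
 \frac{v_{s+1}}{h_{s+1}}\le\sqrt\kappa\,\frac{v_s}{h_s}+C\delta^2\log n .
\end{equation}
Since $v_s\le4h_s$, we conclude that $v_t\lesssim h_t\delta^2\log n$. Now \eqref{A3}, \eqref{A4} and \eqref{eq:onepoint} show that the pair is $C\delta^2\log n$-regular at time $t$. As $C\delta^2\log n\le\delta/2$, the induction is complete.
\end{proof}

\section{Almost orthogonal orbits avoid subspaces}\label{sec:deloc}

In this section we prove the estimate that will verify \eqref{eq:away}. Fix a constant $C_0$. We call points $x^1,\dots,x^R$ \emph{almost orthogonal at time $s$} if
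\begin{equation}\label{eq:orth}
 \big|\scalar{x_s^\alpha}{x_s^\beta}-q\,1_{\alpha=\beta}\big|\le C_0\delta\qquad\text{for all }\alpha,\beta\le R .
\end{equation}

\begin{pro}[Avoidance]\label{pro:B}
Fix a deterministic family of at most $e^{nT^2}$ subsets of $\R^n$, each with at most $e^{T^2}$ points. There is $R_*\le n$ such that the following holds on $\Omega$, outside an event of probability $e^{-n}$. Suppose that $T\le t\le KT$, and that $R_*$ points of one of the sets are almost orthogonal at all times in $[t-T,t]$. Then every orthogonal projection $\Pi$ of rank at most $r_*$ satisfies
\[
 \frac1{R_*}\sum_{\alpha=1}^{R_*}\norm{\Pi x_t^\alpha}^2\lesssim\delta^{1/2}.
\]
\end{pro}

\begin{proof}
For a matrix $W$ with columns $w^1,\dots,w^R\in\R^n$, define
\[
 N_r(W):=\max_{\operatorname{rank}\Pi\le r}\Big(\frac1R\sum_\alpha\norm{\Pi w^\alpha}^2\Big)^{1/2}.
\]
This is a norm. Moreover, $RN_r(W)^2$ is the sum of the $r$ largest eigenvalues of the Gram matrix $(\scalar{w^\alpha}{w^\beta})$. Hence $N_r(MW)\le\norm MN_r(W)$ for $M\in\R^{n\times n}$, and $N_r(W)\le(nR)^{-1/2}\norm W_\HS$. For a tuple of points, let $W_s$ be the matrix with columns $x_s^\alpha$. Let $T_0:=\lceil\log^2n\rceil$. We prove the following statement by induction on $j$.
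\begin{quote}
If $B^{j+2}$ points of one of the sets are almost orthogonal at all times in $[t-jT_0,t]\subset[0,KT]$, then $N_{B^j}(W_t)\le C_j\delta^{1/4}$.
\end{quote}
We stop at the first $j$ with $B^j\ge r_*$ and set $R_*:=B^{j+2}$. This $j$ is bounded in terms of $\eps$, so $jT_0\le T$ and the proposition follows. For $j=1$, the Gram matrix has norm $O(1+B^3\delta)$. Thus $N_B(W_t)^2\lesssim B\delta=\delta^{1/2}$.

Assume the statement for $j$, where $r:=B^j<r_*$. Consider $R:=B^3r$ points that are almost orthogonal on $[t-(j+1)T_0,t]$. Splitting them into $B$ groups, we find $N_r(W_s)\le C_j\delta^{1/4}$ for $t-T_0\le s\le t$. Let $\psi(y):=\phi(y)-dy$. We will show that
\begin{equation}\label{eq:gain}
 N_{Br}(\psi(XW_s))\lesssim\delta^{1/4},\qquad t-T_0\le s\le t .
\end{equation}
This completes the induction, by Lemma~\ref{lem:stab} and the identity
\[
 W_t=(dX)^{T_0}W_{t-T_0}+\sum_{i=0}^{T_0-1}(dX)^i\psi(XW_{t-1-i}).
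\]

To prove \eqref{eq:gain}, fix a tuple of $R$ points. Starting with no queries made, query their orbits up to time $KT$. This takes $L:=R(KT+1)<n$ queries, and $XW_s=GA_s$ for a matrix $A_s\in\R^{L\times R}$ such that $A_s^tA_s$ is the Gram matrix of $W_s$. Call $A\in\R^{L\times R}$ \emph{admissible} if $Q:=A^tA$ satisfies $\abs{Q_{\alpha\beta}-q1_{\alpha=\beta}}\le C_0\delta$ and its $r$ largest eigenvalues sum to at most $C_j^2R\delta^{1/2}$. The matrices $A_s$ that we need are admissible. Let $\tilde A$ be obtained from $A$ by setting its $r$ largest singular values to zero, and let $\tilde Q:=\tilde A^t\tilde A$. Then $Q-\tilde Q$ is positive semidefinite and
\begin{equation}\label{eq:Qtilde}
 \tr(Q-\tilde Q)=\norm{A-\tilde A}_\HS^2\lesssim R\delta^{1/2},\qquad\norm{\tilde Q}\lesssim\frac{R\delta^{1/2}}r,\qquad\norm{\tilde Q}_\HS^2\lesssim\frac{R^2}r .
\end{equation}

We first consider a deterministic admissible $A$. The rows of $\psi(GA)$ are independent and identically distributed; let $\Sigma$ be their covariance matrix. Let $\psi_i^\alpha$ be the coefficients of $\psi(gQ_{\alpha\alpha}^{1/2}Z)$ in the orthonormal Hermite basis. They vanish for even $i$, and $\psi_1^\alpha=O(\delta)$ by the definition of $d$. With $\circ$ denoting the entrywise product, we have
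\[
 \Sigma=Q\circ\Theta,\qquad\Theta_{\alpha\beta}:=\sum_{i\text{ odd}}\frac{\psi_i^\alpha\psi_i^\beta\,Q_{\alpha\beta}^{\,i-1}}{(Q_{\alpha\alpha}Q_{\beta\beta})^{i/2}} .
\]
The diagonal entries of $\Theta$ are $O(1)$ and the others are $O(\delta^2)$. By Schur's product theorem, $\Theta$ and $(Q-\tilde Q)\circ\Theta$ are positive semidefinite. By \eqref{eq:Qtilde},
\[
 \tr\big[(Q-\tilde Q)\circ\Theta\big]\lesssim R\delta^{1/2},\qquad\norm{\tilde Q\circ\Theta}_\HS^2\lesssim R+\frac{\delta^4R^2}r .
\]
Each entry of the Gram matrix of $\psi(GA)$ has variance $O(1/n)$, so this matrix differs from $\Sigma$ by $O(R/\sqrt n)$ in expected Hilbert--Schmidt norm. The sum of the $Br$ largest eigenvalues is subadditive and is bounded by $\sqrt{Br}\norm\cdot_\HS$. Hence
\[
 \E\,N_{Br}(\psi(GA))^2\lesssim\delta^{1/2}+\Big(\frac{Br}R+B\delta^4+\frac{Br}n\Big)^{1/2}\lesssim\delta^{1/2}.
\]
Since $\psi$ is $1$-Lipschitz, the first bound in \eqref{eq:Qtilde} gives the same estimate for $\tilde A$. By the second bound, the function $G\mapsto N_{Br}(\psi(G\tilde A))$ has Lipschitz constant $O(\delta^{1/4}(nr)^{-1/2})$ with respect to $\norm\cdot_\HS$. Gaussian concentration yields
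\begin{equation}\label{eq:conc}
 \mathbb P\big(N_{Br}(\psi(G\tilde A))>C\delta^{1/4}\big)\le e^{-nr}.
\end{equation}

Choose a $1/n$-net, in $\norm\cdot_\HS$, inside the set of admissible matrices. The logarithm of the number of choices of a set, a tuple and a point of this net is at most
\[
 nT^2+RT^2+CLR\log n\lesssim nT^2+TB^6r^2\log n=o(nr),
\]
because $B\le r\le r_*$. So, outside an event of probability $e^{-nr/2}$, none of the corresponding events in \eqref{eq:conc} occurs. Let $A$ be the point of the net closest to $A_s$. Since $\norm{Ga}\le\norm X\abs a$ for all $a$, we have
\[
 N_{Br}\big(\psi(GA_s)-\psi(G\tilde A)\big)\lesssim R^{-1/2}\norm{A_s-\tilde A}_\HS\lesssim\delta^{1/4}.
\]
This proves \eqref{eq:gain}.
\end{proof}

\section{Long-time dynamics}\label{sec:proofs}

\subsection{Evolution of good patches}

On $\Omega$ we have $\norm{Df}\le e^\Lambda$ and $\norm{D^jf}\le C_jn^{(j-1)/2}$. The chain rule and induction on $j$ give
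\begin{equation}\label{eq:der}
 \norm{D^jf^t}\le C_jn^je^{j\Lambda t}.
\end{equation}
Powers of $n$ are harmless in this section, since $n=e^{o(T)}$. We fix a large constant $K_1$, depending on $g$ and $K$, and set
\[
 \theta:=e^{-2\Lambda T},\qquad\omega:=e^{-K_1T},\qquad m:=\lceil4K_1/\lambda\rceil .
\]

\begin{defi}[Patches]
A \emph{patch} consists of a smooth curve $\gamma\colon[-1,1]\to[-1,1]^n$ and a smooth family of linear maps $U(s)\colon\R^k\to\R^n$ such that, for all $s\ne s'$ in $[-1,1]$ and all $\abs\xi=1$,
\begin{gather}
 \frac1n\le\frac{\norm{\gamma(s)-\gamma(s')}}{\theta\abs{s-s'}}\le n,\qquad\frac1n\le\norm{U(s)\xi}\le n,\label{P1}\\
 \theta^{-1}\norm{\gamma^{(m+1)}(s)}\le e^{-m\lambda T/2},\qquad\norm{U^{(m)}(s)}\le e^{-m\lambda T/2}.\label{P2}
\end{gather}
Its \emph{chords} are the pairs $(\gamma(s),\gamma(s'))$, and its \emph{vectors} are the tangent vectors $U(s)\xi$ at $\gamma(s)$. The patch is \emph{good} if all its chords and vectors are $\delta$-regular at all times $t\le KT$.
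\end{defi}

Being a patch is a condition that does not involve $X$. By interpolation between \eqref{P1} and \eqref{P2},
\begin{equation}\label{eq:inter}
 \theta^{-1}\norm{\gamma^{(j+1)}(s)}+\norm{U^{(j)}(s)}\lesssim n,\qquad0\le j\le m .
\end{equation}
To a chord or a vector, respectively, we associate the \emph{increment}
\[
 u_t:=\frac{f^t(\gamma(s'))-f^t(\gamma(s))}{s'-s}\qquad\text{or}\qquad u_t:=Df^t(\gamma(s))U(s)\xi .
\]
Up to time $T$, the curve has diameter at most $2ne^{-\Lambda T}$. Since $\delta T=o(1)$, every increment of a good patch therefore satisfies
\begin{equation}\label{eq:growth}
 \norm{u_T}\sim e^{\lambda T}\norm{u_0}.
\end{equation}

We now subdivide a patch. First cut $[-1,1]$ into $n^3$ equal intervals. By \eqref{eq:inter}, $\gamma'/\theta$ and $U$ vary by $O(n^{-2})$ on each of them. Then cut each of these into equal intervals $J$, with midpoints $s_J$, such that
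\[
 \abs J\sim\frac{\theta e^{-\lambda T}}{\norm{\gamma'(s_J)}}\le ne^{-\lambda T}.
\]
Let $\iota_J\colon[-1,1]\to J$ be the increasing affine bijection. The \emph{child} associated with $J$ is
\[
 \gamma_J:=f^T\circ\gamma\circ\iota_J,\qquad U_J:=e^{-\lambda T}\big[(Df^T(\gamma)U)\circ\iota_J\big]\big(U(s_J)^*U(s_J)\big)^{-1/2}.
\]

\begin{lem}[Children]\label{lem:child}
On $\Omega$, if all increments of a patch satisfy \eqref{eq:growth}, then all its children are patches.
\end{lem}

\begin{proof}
On $J$ we have $\norm{\gamma(s)-\gamma(s')}\sim\norm{\gamma'(s_J)}\abs{s-s'}$ and $\norm{U(s)\xi}\sim\norm{U(s_J)\xi}$. By \eqref{eq:growth}, both quantities in \eqref{P1} are therefore $\sim1$ for the child.

The $m$-th derivatives of $Df^T(\gamma)U$ and $Df^T(\gamma)\gamma'/\theta$ are sums of boundedly many terms. In each term, some $D^{j+1}f^T$ is applied to $j$ derivatives of $\gamma$ and to one derivative, possibly of order zero, of $U$ or $\gamma'/\theta$. By \eqref{eq:der} and \eqref{eq:inter}, such a term has norm at most $n^Ce^{(j+1)\Lambda T}\theta^j\le n^Ce^{\Lambda T}$. For the child, both quantities in \eqref{P2} are thus at most $n^Ce^{\Lambda T-m\lambda T}\le e^{-m\lambda T/2}$.
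\end{proof}

Next we attach a cloud to each patch. Take the Taylor polynomials of $\gamma$ and $U$ at $0$, of degrees $m$ and $m-1$, and round the entries of their coefficients to $\omega^2\mathbb Z$. By \eqref{P2}, the resulting polynomials satisfy
\[
 \norm{\gamma-\tilde\gamma}+\norm{\gamma'-\tilde\gamma'}+\norm{U-\tilde U}\le\omega\qquad\text{on }[-1,1].
\]
Let $\Xi:=\omega^2\mathbb Z\cap[-1,1]$. The cloud of the patch consists of the pairs
\[
 \big(\tilde\gamma(s),\tilde\gamma(s')\big)\qquad\text{and}\qquad\big(\tilde\gamma(s),\tilde\gamma(s)+\omega\tilde U(s)\xi\big),
\]
where $s\ne s'$ lie in $\Xi$, and $\xi$ lies in a fixed minimal $\omega$-net of the unit sphere of $\R^k$. It has at most $e^{CkT}$ elements. By \eqref{eq:inter}, all patches together produce at most $e^{CnkT}$ clouds. They produce at most $e^{CnT}$ sets $\tilde\gamma(\Xi)$, each with at most $e^{CT}$ points. Hence Propositions~\ref{pro:A} and~\ref{pro:B} apply to these two families.

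A \emph{proxy} of a chord or a vector is a pair of the corresponding type in the cloud whose parameters are within $\omega$ of the given ones. Every chord and every vector has a proxy, and every pair in the cloud is a proxy. Define the increment $\tilde u_t$ of a proxy as the difference of its two orbits, divided by the difference of its two parameters or by $\omega$, respectively.

Let $t\le(K+1)T+1$. By \eqref{eq:der}, the orbits of a chord or vector and those of its proxy are within $e^{3\Lambda(K+2)T}\omega$ of each other, and $\norm{u_t-\tilde u_t}$ obeys the same bound. For chords, this is seen by writing $u_t$ as the average of $(f^t\circ\gamma)'$ between $s$ and $s'$. For vectors it is Taylor's formula. Also $\norm{u_0}\ge\theta/n$. If either of the two objects is $2\delta$-regular before time $t$, then its increment at time $t$ has norm $\gtrsim\theta/n$, by Lemma~\ref{lem:H} and $\delta T=o(1)$. For large $K_1$ we thus obtain the following \emph{transfer principle}.
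\begin{quote}
Let $t\le(K+1)T$. If $\norm{u_t}$ or $\norm{\tilde u_t}$ is $\gtrsim\theta/n$, then the quantities in Definition~\ref{def:reg} at time $t$ differ by $o(\delta)$ between a chord or vector and its proxy. This is the case if one of the two is $2\delta$-regular before time $t$.
\end{quote}
Let $\Omega_1\subset\Omega$ be the event on which the conclusions of both propositions hold, with a sufficiently large $C_0$ in \eqref{eq:orth}. Its probability is at least $1-e^{-cn}$.

\begin{pro}[Good patches reproduce]\label{pro:step}
On $\Omega_1$, every good patch has the following properties.
\begin{enumerate}[(i)]
\item The intervals $J$ whose children are not good patches have total length at most $e^{-\lambda T/2}$.
\item For every $e\in\R^n$ with $\norm e\le1$ and every $t_0\le t\le KT$, the set of $s$ with $\abs{\scalar e{f^t(\gamma(s))}}>2\delta^{1/8}$ has measure at most $e^{-\lambda T/2}$.
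\end{enumerate}
\end{pro}

\begin{proof}
By transfer, all pairs in the cloud are $2\delta$-regular up to time $KT$. For an orthogonal projection $\Pi$ of rank at most $r_*$ and $t_0\le t\le KT$, consider
\[
 \mathcal B(\Pi,t):=\big\{s\in\Xi:\norm{\Pi f^t(\tilde\gamma(s))}>\delta^{1/8}\big\}.
\]
Suppose that this set contains $R_*$ parameters with mutual distances at least $e^{-\lambda T}$. The corresponding points $\tilde\gamma(s)$ have mutual distances at least $e^{-4\Lambda T}$. By \eqref{eq:K}, they are almost orthogonal at all times in $[(K-2)T,KT]$. Proposition~\ref{pro:B} then gives $\delta^{1/4}\lesssim\delta^{1/2}$, a contradiction. Hence $\mathcal B(\Pi,t)$ is covered by $n$ intervals of length $2e^{-\lambda T}$. Choosing for $\Pi$ the projection onto $\R e$ proves (ii).

For (i), let $\Pi$ be the projection that Proposition~\ref{pro:A} assigns to the cloud. Discard all intervals $J$ within distance $\omega$ of $\mathcal B(\Pi,t_0)$. Their total length is $O(n^2e^{-\lambda T})$. For any other $J$, the proxies of all chords and vectors with parameters in $J$ satisfy \eqref{eq:away}. They are therefore $\delta/2$-regular on $[KT,(K+1)T]$. By transfer, these chords and vectors are $\delta$-regular on all of $[0,(K+1)T]$. Up to scalar multiples of the vectors, their images at time $T$ are the chords and vectors of the child. By Lemma~\ref{lem:child}, the child is a good patch.
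\end{proof}

\subsection{Proofs of the main results}

Let $\mathbf e_1,\dots,\mathbf e_n$ be the coordinate vectors, normalized by $\norm{\mathbf e_i}=1$, and let $V:=\mathrm{span}(\mathbf e_1,\dots,\mathbf e_k)$. Cut every line in $[-1,1]^n$ parallel to $\mathbf e_1$ into equal segments $\gamma(s)=x^*+\theta_1s\,\mathbf e_1$, $\abs s\le1$, where $\theta_1\sim\theta$. With the constant frame $U\xi:=\sum_i\xi_i\mathbf e_i$, these segments are patches. We call them \emph{initial}.

\begin{lem}[Initial patches]\label{lem:init}
Fix an initial patch with $\norm{x^*}^2\ge1/4$. On $\Omega$, outside an event of probability $e^{-cn\delta^4}$, all its children are good patches. Moreover, for $t\le T$, all its points $x$ and all its increments satisfy
\begin{equation}\label{eq:init}
 \cW(x_t)\le Ce^{-ct}+\delta,\qquad\norm{u_t}\sim e^{\lambda t}\norm{u_0}.
\end{equation}
\end{lem}

\begin{proof}
With the stated probability, no probe of the first kind for this single cloud raises an alarm when started from $E=0$. So \eqref{A2}--\eqref{A4} and \eqref{eq:Delta} hold with $\Pi=0$ up to time $(K+1)T$. Consider a pair $(x,x')$ in the cloud. By Lemma~\ref{lem:q} and \eqref{A2} applied to $(x_t,0)$,
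\[
 \big|\norm{x_t}^2-q\big|\lesssim e^{-ct}+\delta^2 .
\]
The same bound holds for $x'$, and by \eqref{A4} it holds for $\cW(x_t)$. From \eqref{eq:Delta} and \eqref{A3} we get
\begin{equation}\label{eq:inith}
 h_{t+1}\sim h_t,\qquad\abs{h_{t+1}-H(h_t)}\lesssim v_t+(e^{-ct}+\delta^2)h_t .
\end{equation}
The vector $x-x'$ has at most $k$ nonzero entries, and the entries of $x,x'$ are bounded. Thus $v_0\lesssim\sqrt{k/n}\,h_0\le\delta^2h_0$. By \eqref{A2} and \eqref{eq:inith}, $v_t\lesssim\delta^2h_t$ up to any fixed time $t_1$.

Choose $t_1$ large. For $t\ge t_1$ we show inductively that $v_t\lesssim h_t\delta^2\log n$. If this holds up to time $t$, then \eqref{eq:inith} gives $h_{t+1}\ge\sqrt\kappa\,h_t$. Here we use $h_t=o(\delta)$ for $t\le T$, and Lemma~\ref{lem:H} started at time $T$ afterwards. Hence \eqref{A2} yields \eqref{eq:v}, which continues the induction.

By \eqref{eq:inith}, we now have $h_t\sim e^{\lambda t}h_0$ for $t\le T$, and the pair is $\delta/2$-regular on $[T,(K+1)T]$. In particular, its increments have norm $\gtrsim\theta/n$. The transfer principle and Lemma~\ref{lem:child} complete the proof.
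\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:entropy}]
The initial segments with $\norm{x^*}^2<1/4$ fill a fraction of at most $e^{-cn}$ of the cube. By Fubini's theorem and Markov's inequality, $X$ has the following property with probability at least $1-e^{-\sqrt n}$: the event $\Omega_1$ occurs, and the conclusion of Lemma~\ref{lem:init} holds for initial segments filling a fraction of at least $1-e^{-\sqrt n}$ of the cube. Fix such an $X$ and such a segment.

Its children form generation $1$, and the good children of the patches in generation $j$ form generation $j+1$. A patch in generation $j$ is the image under $f^{jT}$ of an affinely parametrized subsegment, and its frame spans $Df^{jT}V$. By Proposition~\ref{pro:step}(i), these subsegments fill a fraction of at least
\begin{equation}\label{eq:survive}
 (1-e^{-\lambda T/2})^{j-1}
\end{equation}
of the segment. Let $x_0$ lie in one of them. Every nonzero $u\in V$, viewed as a tangent vector at $x_0$, is $\delta$-regular at all times in $[T,jT]$. Together with \eqref{eq:init}, this gives
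\begin{equation}\label{eq:final}
 \cW(x_t)\le Ce^{-ct}+\delta,\qquad\norm{Df^t(x_0)u}=e^{\lambda t+O(1+\delta t)}\norm u
\end{equation}
for all $u\in V$ and $t\le jT$. By the min--max principle, $\sigma_k(Df^t(x_0))\ge e^{\lambda t-C(1+\delta t)}$. The choice $j=\lceil t_*/T\rceil$ proves the volume bound in (i). The sets in (i) are compact, nonempty and decreasing in $t_*$, so they have a common point.

For (ii) we use a consequence of Yomdin's theorem \cite{Yom}, see also \cite{Koz}. Every $C^\infty$ self-map $\hat f$ of a compact Riemannian manifold satisfies
\[
 \htop(\hat f)\ge\limsup_{t\to\infty}\frac1t\log\int(\sigma_1\cdots\sigma_k)(D\hat f^t(x))\,\di x
\]
for every $k$ up to the dimension. Embed the cube in the torus $(\R/6\mathbb Z)^n$. Let $\hat f$ be the product of $f$ with a smooth cutoff function that has values in $[0,1]$, equals $1$ on the cube, and is supported in $(-2,2)^n$. Since $\hat f$ maps the torus into the cube, $\htop(\hat f)=\htop(f)$. Now \eqref{eq:survive} and \eqref{eq:final} imply
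\[
 \htop(f)\ge k(\lambda-C\delta)-2e^{-\lambda T/2}\ge\tfrac\lambda2\,n^{1-\eps}.
\]
The upper bound holds because $f$ is a $3g$-Lipschitz map of an $n$-dimensional cube.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t_*:=e^{\lambda T/8}$, which exceeds $\exp(n^c)$ for $c<\eps/1000$. By \eqref{eq:survive}, with probability at least $1-e^{-\lambda T/4}$ the point $x_0$ belongs to all generations $j\le\lceil t_*/T\rceil$. Then \eqref{eq:final} holds for all $t\le t_*$. This proves (i) and the lower bound in (ii).

The joint law of $(X,x_0)$ is invariant under permutations of the coordinates. By a union bound, \eqref{eq:final} therefore holds simultaneously for $u=\mathbf e_1,\dots,\mathbf e_n$ with probability at least $1-ne^{-\lambda T/4}$. On this event $\sigma_1(Df^t(x_0))\le\sqrt n\,e^{\lambda t+C(1+\delta t)}$, which completes (ii).

For (iii), fix $t\le t_*$ and $0\le s\le t-n^\eps$. Choose $j\ge1$ with $t_0\le t-jT\le KT$; then $s\le jT$. Consider a subsegment of generation $j$. By \eqref{eq:init} and regularity, $\norm{Df^s\mathbf e_1}\lesssim\norm{Df^{jT}\mathbf e_1}$ along it. Its image at time $s$ thus has diameter $O(n\theta)$. Apply Proposition~\ref{pro:step}(ii) at time $t-jT$, with $e$ any point of this image. We find that $\abs{\scalar{x_s}{x_t}}\le3\delta^{1/8}$ outside a fraction $e^{-\lambda T/2}$ of the subsegment. A union bound over the at most $t_*^2$ pairs $(s,t)$ finishes the proof.
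\end{proof}

\begin{proof}[Proof of Corollary \ref{coro}]
By the variational principle, there is an ergodic measure with entropy at least $\htop(f)/2$. Ruelle's inequality \cite{Ruelle} bounds this entropy by the sum of the positive Lyapunov exponents, and each exponent is at most $\log(3g)$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:G}}

Write $a'=a+b\xi$ with $\abs\xi=1$, normalize $\norm\mu=1$, and divide each inequality by the power of $b$ on its right-hand side. Express the norms in \eqref{G3} as suprema of scalar products with unit vectors $e\in E$. We first fix the parameters $(a,b,\xi,\mu,e)$. We show that each inequality then holds with $\delta^2/2$ in place of $\delta^2$, outside an event of probability $Ce^{-cn\delta^4}$.

The rows of $G$ are independent, and $\abs{\phi(y)-\phi(y')}/b\le\abs{G\xi}$. So \eqref{G1} and \eqref{G2} concern averages of $n$ independent centered variables with bounded subexponential norm, and Bernstein's inequality applies. Both expressions in \eqref{G3} have the form $n^{-1}\sum_ie_i\zeta_i$, where $\sum_ie_i^2=n$ and the $\zeta_i$ are independent and centered with bounded subgaussian norm. Here we use that $\phi$ is odd and that $\abs{\hat\mu}\le\eta^{-1/2}$. Hoeffding's inequality applies to these sums.

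For \eqref{G4}, use the exponential Markov inequality together with
\[
 \E\exp\big((\abs{gZ}-\log n)_+^2/(4g^2)\big)\le1+1/n .
\]
The left-hand side of \eqref{G5} is the $L^1$-distance between an empirical distribution function and its mean, so its expectation is $O(n^{-1/2})$. It is a $2n^{-1/2}$-Lipschitz function of $G$, and Gaussian concentration applies.

With probability at least $1-e^{-cn^2}$, all entries of $G$ are bounded by $n$. On this event all the normalized expressions are $n^C$-Lipschitz in the parameters. This holds up to $b=0$, because
\[
 \frac{\phi(y')-\phi(y)}b=(G\xi)\int_0^1\phi'(Ga+ub\,G\xi)\,\di u .
\]
The parameters range over a bounded set of dimension $O(r_*)$. It therefore suffices to consider a net with $\exp(Cr_*\log n)$ points. Since $r_*\log n=o(n\delta^4)$, a union bound proves the lemma.\qed

\end{document}
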